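\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\prob}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{Central Limit Theorem in the Disordered Dimer Model on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study perfect matchings of a box in $\Z^d$, $d\ge2$, with i.i.d.\ edge weights that have a positive density on an interval and a finite $(2+\eps)$-moment. We prove that the variance of the free energy is asymptotic to a positive multiple of the volume, and that the free energy satisfies a Gaussian central limit theorem. This holds at every temperature, including zero, where the free energy is the weight of the optimal perfect matching. It answers a question of Lam and Sen. We also prove a form of correlation decay: once an arbitrarily small fraction of the weights is averaged out, the edge probabilities are asymptotically local. In addition, the model has no first-order transition in the temperature. The proof analyzes the infinite paths along which two equilibrium states disagree.
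\end{abstract}

\section{Introduction}

A dimer configuration, or perfect matching, is a set of edges covering each vertex of a graph exactly once. The planar dimer model was solved by Kasteleyn \cite{Kas} and by Temperley and Fisher \cite{TF}. With independent random edge weights, it becomes a model of flux lines in a disordered medium, which in two dimensions is predicted to be glassy at all temperatures, without a phase transition \cite{ZLH}. At zero temperature it is the lattice version of the random assignment problem.

Much more is known when unmatched vertices, or monomers, are allowed. Dey and Krishnan \cite{DK} proved a central limit theorem for the disordered monomer-dimer free energy on cylinder graphs. Lam and Sen \cite{LS} proved it on all bounded degree graphs, by establishing exponential decay of correlation. At zero temperature, Krishnan and Ray \cite{KR} obtained uniqueness of the limiting ground state and a central limit theorem on tori. For locally tree-like graphs, see \cite{Cao,JLS}.

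These arguments rely on the fact that a disagreement between two matchings can be stopped by creating a monomer. In the pure dimer model this is impossible. Even with constant weights, correlations in the plane decay only polynomially, and in three dimensions two independent samples disagree along macroscopic loops \cite{QT}. Lam and Sen \cite[Section~4]{LS} asked whether the disordered pure dimer model on a box in $\Z^d$ nevertheless has decay of correlation and a Gaussian free energy, in all dimensions and at all temperatures.

The results we know of in this direction concern models with additional structure. Duits and Van Peski \cite{DV} proved a central limit theorem for an integrable family of Gamma weights on the Aztec diamond, whose partition function is a product of independent variables. Mordant \cite{Mor} proved one for the assignment problem on the complete bipartite graph. Moulard and Toninelli \cite{MT} treated planar disorder that is constant along layers. Berestycki, Laslier and Ray \cite{BLR} treated planar height fluctuations under an invariance principle for an associated random walk. Here we prove the central limit theorem on $\Z^d$ for every $d\ge2$ and every temperature, together with a smoothed form of correlation decay.

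\subsection{The model and main results}

Let $d\ge2$. For even $L$, let $\Lambda_L=\{1,\dots,L\}^d$, with edge set $E_L$. The edges of $\Z^d$ carry i.i.d.\ weights $w=(w_e)$ with law $\rho$. We assume throughout that
\begin{equation}\label{eq:ass}
\rho\text{ is equivalent to Lebesgue measure on an interval},\qquad \E|w_e|^{2+\eps}<\infty\text{ for some }\eps>0.
\end{equation}
The interval may be unbounded, so Gaussian, exponential and uniform weights all qualify. We identify a matching $M$ with its indicator vector $(M_e)$. For $0<\beta<\infty$, the Gibbs measure on perfect matchings of $\Lambda_L$ and the free energy are
\[
\mu_L(M)=Z_L^{-1}e^{\beta\, w\cdot M},\qquad F_L=\beta^{-1}\log Z_L .
\]
For $\beta=\infty$, we set $F_L=\max_M w\cdot M$, and $\mu_L$ is the point mass at the almost surely unique maximizer.

\begin{thm}\label{thm:clt}
Let $d\ge2$ and $\beta\in(0,\infty]$, and assume \eqref{eq:ass}. There is $\sigma^2\in(0,\infty)$ such that, as $L\to\infty$ through even integers,
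\[
\frac{\Var(F_L)}{L^d}\to\sigma^2
\qquad\text{and}\qquad
\frac{F_L-\E F_L}{L^{d/2}}\stackrel{d}{\to}N(0,\sigma^2).
\]
\end{thm}

\begin{rem}
Replacing $w$ by $-w$ gives the theorem for the minimum weight perfect matching. Unlike the result of \cite{LS}, the theorem does not extend to all bounded degree graphs. On an even cycle the free energy is, up to $O(1)$, the maximum of two independent sums, and the limit is not Gaussian.
\end{rem}

Theorem~\ref{thm:clt} comes from a locality property of the edge probabilities $p^L_e=\mu_L(e\in M)=\partial_{w_e}F_L$. Let $P_\theta$ be the operator that averages a function of $w$ over a resampling of each weight, independently with probability $\theta$.

\begin{thm}\label{thm:decay}
Under the same assumptions, there are measurable functions $\pi_e(w)\in[0,1]$, covariant under the automorphisms of $\Z^d$, such that for every $\theta\in(0,1]$,
\[
L^{-d}\sum_{e\in E_L}\E\big|P_\theta p^L_e-P_\theta\pi_e\big|\to0 .
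\]
\end{thm}

A measurable function can be approximated by functions of finitely many weights. So, for all but a vanishing fraction of the edges, $P_\theta p^L_e$ is determined to any given accuracy by the weights in a ball around $e$ whose radius does not depend on $L$. We do not prove the unsmoothed statement $\theta=0$, and we obtain no rate of convergence. The argument also excludes first-order transitions.

\begin{cor}\label{cor:diff}
The limit $f(\beta)=\lim_L L^{-d}\,\E F_L$ exists and is continuously differentiable on $(0,\infty)$.
\end{cor}

The proof superimposes two infinite-volume equilibrium states and counts the infinite paths along which they disagree. Suppose first that there are at least three. At positive temperature, we reconnect their ends in all possible ways and conclude that they cannot carry a difference between edge probabilities. This step builds on the cluster swapping of Sheffield \cite{She}, and on the chain swapping and patching that Chandgotia, Sheffield and Wolfram \cite{CSW} used to compare nondisordered states of different flux. At zero temperature, we show that even two infinite paths would make one weight a function of the rest of the configuration. This contradicts the flexibility of ground states, a notion used by Newman and Stein \cite{NS} and in \cite{KR}.

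Suppose next that there are at most two infinite paths. Exchanging the two matchings in a box of side $R$ then creates a bounded number of defects, which can be repaired by changing $O(R)$ edges. The boundary between the two states thus behaves like a curve in every dimension. This lets us apply in all dimensions the argument of Imry and Ma \cite{IM} and Aizenman and Wehr \cite{AW}, which for discrete spins is normally confined to $d\le2$.

Section~\ref{sec:decay} proves Theorem~\ref{thm:decay} and Corollary~\ref{cor:diff}. Section~\ref{sec:clt} proves Theorem~\ref{thm:clt}, and Section~\ref{sec:open} contains some open questions.

\section{Correlation decay}\label{sec:decay}

A vertex is \emph{black} if its coordinate sum is even, and \emph{white} otherwise. Stationarity and covariance refer to translations by black vertices, unless stated otherwise. Let $B_R=[-R,R]^d\cap\Z^d$, let $E(B)$ be the set of edges inside $B$, and let $M(x)$ be the partner of $x$ in $M$. We put $\beta^{-1}=0$ if $\beta=\infty$. Positive constants $c,C$ depend only on $d,\beta,\rho$.

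Extend $\mu_L$ by leaving all edges outside $\Lambda_L$ empty, and view $(w,\mu_L)$ from a uniformly chosen black vertex $z\in\Lambda_L$. These random pairs are tight. Following the metastate construction of \cite{AW}, we call a subsequential limit $(w,\mu)$ in law a \emph{local limit}. It is stationary, and $\mu$ is supported on perfect matchings of $\Z^d$. Fix one local limit and set
\[
\pi_e(w)=\E\big[\mu(e\in M)\mid w\big].
\]
The main estimate says that $\pi$ is an approximate subgradient of the convex function $F_L$.

\begin{prop}\label{prop:main}
There is a constant $C_1$ with the following property. Let $L\to\infty$ along any sequence having a local limit, and let $\eta>0$. Then, with probability tending to one as first $L\to\infty$ and then $R\to\infty$,
\begin{equation}\label{eq:sub}
F_L(w+v)-F_L(w)\ge v\cdot\pi(w)-\eta\|v\|_1-C_1R^{d/2}\qquad\text{for all }v\in[-1,1]^{E(z+B_R)}.
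\end{equation}
\end{prop}

We first derive its consequence for $q_e=p^L_e-\pi_e$. Let $S$ be an independent random set that contains each edge independently with probability $1/2$, and put $\bar q_e=\E[q_e\mid S,w_{S^c},w_e]$.

\begin{lem}\label{lem:weak}
We have $L^{-d}\sum_{e\in E_L}\E|\bar q_e|\to0$.
\end{lem}

\begin{proof}
It suffices to work along a sequence having a local limit. Let $\cF=\sigma(S,w_{S^c})$, and let $\psi:\R\to[-1,1]$ be continuous. Define
\[
g_e=\1_{\{e\in S\cap E_L\}}\operatorname{sign}\E[\psi(w_e)q_e\mid\cF].
\]
We claim that the nonnegative numbers $\E[g_e\psi(w_e)q_e]$ satisfy
\begin{equation}\label{eq:test}
L^{-d}\sum_{e\in E_L}\E[g_e\psi(w_e)q_e]\to0 .
\end{equation}

Write $w_e=T(\xi_e)$, with $\xi_e$ standard Gaussian and $T$ increasing. By \eqref{eq:ass}, $T$ is locally absolutely continuous and $T'>0$ a.e. Given $\eta>0$, we can therefore choose $\chi\in C_c^\infty(\R)$ with $\E|\chi(\xi_e)T'(\xi_e)-\psi(w_e)|\le\eta$. Fix $\lambda>0$, and let $t=\lambda R^{-d/2}$ and $B=z+B_R$. Set
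\[
w^t_e=T\big(\xi_e+tg_e\chi(\xi_e)\big)\quad\text{for }e\in E(B),
\]
leave the other weights unchanged, and put $u=w^t-w$. For large $R$ we have $\|u\|_\infty\le1$. Since $T'$ is locally integrable,
\begin{equation}\label{eq:lin}
\E\sum_{e\in E(B)}|u_e/t-g_e\psi(w_e)|\le(\eta+o(1))|E(B)| .
\end{equation}
Here and below, $o(1)$ refers to $L\to\infty$ followed by $R\to\infty$.

Given $\cF$ and $z$, each perturbed coordinate has density $1+O(t)$ relative to its original law. As $t^2R^d=\lambda^2$, the law of $(z,w^t)$ has a density relative to that of $(z,w)$ whose $L^2$ norm is bounded uniformly in $L$ and large $R$. This has two consequences. First, approximating $\pi_e$ in $L^2$ by bounded continuous local functions gives
\begin{equation}\label{eq:pi}
\E\sum_{e\in E(B)}|\pi_e(w^t)-\pi_e(w)|=o(R^d).
\end{equation}
Second, \eqref{eq:sub} holds at $w^t$ with probability $1-o(1)$. Apply it with $v=-u$, and add the convexity inequality $F_L(w^t)-F_L(w)\ge u\cdot p^L(w)$. We get
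\[
u\cdot\big(p^L(w)-\pi(w^t)\big)\le\eta\|u\|_1+C_1R^{d/2}.
\]
Dividing by $tR^d=\lambda R^{d/2}$ and using \eqref{eq:lin} and \eqref{eq:pi}, we obtain
\[
R^{-d}\,\E\sum_{e\in E(B)}g_e\psi(w_e)q_e\le C\eta+C_1/\lambda+o(1).
\]
Each edge of $E_L$ lies in $E(B)$ with probability at least $cR^d/L^d$. Since $\eta$ and $\lambda$ are arbitrary, \eqref{eq:test} follows.

Now regard $\bar q_e$ as a function of $s=w_e$. It does not depend on whether $e\in S$. So \eqref{eq:test} says that $\E|\int\psi\,\bar q_e\,d\rho|\to0$ on average over $e$. By approximation, the same holds when $\psi$ is the indicator of an interval. Divide $\R$ into $m$ intervals of equal $\rho$-measure. The contribution of $p^L_e$ to $\bar q_e$ is nondecreasing in $s$ with values in $[0,1]$, so it is within $1/m$ in $L^1$ of its averages over these intervals. The corresponding error for the fixed function $\pi_e$ also tends to zero as $m\to\infty$. This proves the lemma.
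\end{proof}

Write $\varphi=\sum_A\varphi_A$ for the Hoeffding decomposition of a square integrable function of $w$. Here $A$ runs over finite sets of edges, and the terms are orthogonal. We have
\[
\E\bar q_e^{\,2}=\sum_A2^{-|A\setminus\{e\}|}\|(q_e)_A\|_2^2,\qquad
\|P_\theta q_e\|_2^2=\sum_A(1-\theta)^{2|A|}\|(q_e)_A\|_2^2 .
\]
Hence $\|P_\theta q_e\|_2^2\le2^k\E|\bar q_e|+(1-\theta)^{2k}$ for every $k\ge1$, and Lemma~\ref{lem:weak} gives the convergence in Theorem~\ref{thm:decay}. It remains to prove Proposition~\ref{prop:main} and the full covariance of $\pi$.

\subsection{Equilibrium states}

An \emph{environment} $\omega$ is either $w$ or a local limit $(w,\mu)$. A \emph{state over $\omega$} is a random perfect matching $M$ of $\Z^d$ such that $(\omega,M)$ is stationary. Writing $\Ent$ for Shannon entropy, we define
\begin{equation}\label{eq:ff}
\ff(M\mid\omega)=\lim_{R\to\infty}R^{-d}\Big(\E\sum_{e\in E_R}w_eM_e+\beta^{-1}\Ent(M|_{E_R}\mid\omega)\Big),
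\end{equation}
with $R$ even. By subadditivity, the limit exists and is at most the $R$-th term plus $C/R$. For a stationary pair, $\ff(M,M'\mid\omega)$ is defined using the total weight and the joint entropy. It is at most $\ff(M\mid\omega)+\ff(M'\mid\omega)$.

We will repeatedly use the Gibbs variational principle: on a finite graph, the free energy is the maximum of mean weight plus $\beta^{-1}$ times entropy, and the maximizer is the Gibbs measure.

\begin{lem}\label{lem:var}
The limit $f=\lim L^{-d}\E F_L$ exists, and every state satisfies $\ff(M\mid\omega)\le f$. Equality holds if $\omega=(w,\mu)$ is a local limit and $M$ is sampled from $\mu$.
\end{lem}

\begin{proof}
Let $\zeta$ range over the possible sets of dimers leaving $\Lambda_R$. There are at most $e^{CR^{d-1}}$ of them. Let $F^\zeta$ be the free energy of the part of $\Lambda_R$ not covered by $\zeta$. Conditioning on $\zeta$ gives
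\[
\ff(M\mid\omega)\le R^{-d}\,\E\max_\zeta F^\zeta+o(1)=R^{-d}\max_\zeta\E F^\zeta+o(1).
\]
For the equality, truncate the weights at level $a$. This costs at most $CR^d\,\E|w_e|\1_{\{|w_e|>a\}}$. After truncation, the bounded differences inequality gives $\E\max_\zeta(F^\zeta-\E F^\zeta)\le CaR^{d-1/2}$.

Take the best $\zeta$, and reflect it repeatedly across the faces of the cube. This gives compatible boundary conditions on an array of $(2k)^d$ cubes. Attach a slab of thickness $R$ to each face of the array. Cut each slab into planar $R\times2R$ rectangles, each resting with a long side on two mirror-image cubes. The vertices of this side that are covered by protruding dimers form a symmetric set. The rectangle is a union of $R$ nested U-shaped paths. Each has an even number of vertices, and has either both ends or neither end already covered. So the rest of the rectangle can be perfectly matched.

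Place the array and its slabs in $\Lambda_{(2k+2)R}\subseteq\Lambda_L$, with $k$ maximal. The remainder of $\Lambda_L$ is a union of cubes of side two. Therefore
\[
\E F_L\ge(2k)^d\max_\zeta\E F^\zeta-C(L^d/R+RL^{d-1}).
\]
It follows that $\ff(M\mid\omega)\le\liminf L^{-d}\E F_L$ for every state.

Conversely, $F_L=\mu_L(w\cdot M)+\beta^{-1}\Ent(\mu_L)$. Tile $\Z^d$ by translates of $\Lambda_R$ with a random black offset, and use subadditivity of entropy. Along a sequence having a local limit, $\limsup L^{-d}\E F_L$ is then at most $C/R$ plus the $R$-th term of \eqref{eq:ff} for that limit. Let $R\to\infty$. Since every sequence has a subsequence with a local limit, all the assertions follow.
\end{proof}

An \emph{equilibrium state} is one with $\ff=f$. An equilibrium state over $\omega$ is also one over $w$, because conditioning reduces entropy. Over $w$, the functional $\ff$ is affine and upper semicontinuous in the law of $(w,M)$. Hence almost every ergodic component of an equilibrium state is an equilibrium state. The weights remain i.i.d.\ in these components, since their law is ergodic.

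An \emph{equilibrium pair} consists of two equilibrium states $M,M'$ over $\omega$ that are conditionally independent given $\omega$. Their sum $K=M+M'$ is a \emph{double matching}, that is, a nonnegative integer function on edges whose sum at each vertex is two. Its components are doubled edges, finite cycles and bi-infinite paths. We call the last kind \emph{infinite paths}.

We orient the edges of the first matching from black to white, and those of the second from white to black. Decompositions of $K$ into two perfect matchings then correspond to orientations of its components. As in \cite{CSW}, let $(N,N')$ be obtained from $(M,M')$ by reversing each infinite path independently with probability $1/2$. A \emph{modification} of $K$ is a double matching that differs from it on finitely many edges.

\begin{lem}\label{lem:gibbs}
Let $(M,M')$ be an equilibrium pair.
\begin{itemize}
\item[(a)] Given $\omega$ and the pair outside a finite box, $M$ and $M'$ are independent inside the box, with the Gibbs laws for their boundary conditions. The same holds for $(N,N')$.
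\item[(b)] If $\beta<\infty$, any almost sure property of $(\omega,K)$ holds almost surely for $(\omega,\widetilde K)$, for all modifications $\widetilde K$. If $\beta=\infty$, then almost surely $w\cdot(\widetilde K-K)\le0$ for all modifications.
\end{itemize}
\end{lem}

\begin{proof}
In a box of side $R$, the two pairs determine each other up to $O(R^{d-1})$ bits, one for each piece of a path entering the box. They also have the same total weight. So both have $\ff=2f$, the largest possible value.

Part (a) now follows by the argument of Lanford and Ruelle \cite{LR}. Let $B\subset B_{m-1}$ be a box. Take a periodic family of disjoint translates of $B_m$, with a random offset, and resample the pair from the Gibbs laws in the corresponding translates of $B$. Consider the conditional law in $B$, given $\omega$ and the rest of $B_m$. The increase in $\ff$ is at least a positive multiple of the expected deficit of this law in the Gibbs variational principle. So the deficit is zero. Now let $m\to\infty$.

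For (b), a modification $\widetilde K$ affects finitely many infinite paths. Their ends are paired in one way by $K$ and in another by $\widetilde K$. The union of two pairings is bipartite. So we can label these ends incoming and outgoing in such a way that each path of $K$, and each path of $\widetilde K$, gets both labels. With positive conditional probability, $(N,N')$ induces this labelling. In that case $\widetilde K$ is the sum of two perfect matchings that differ from $N$ and $N'$ on finitely many edges. There are countably many modifications, so (b) follows from (a).
\end{proof}

Call a state over $w$ \emph{flexible} if, for every $e$, the conditional law of $w_e$ given $M$ and the other weights $w_{\ne e}$ is absolutely continuous. Equivalently, the law of $(w_e,w_{\ne e},M)$ is absolutely continuous with respect to $\rho\otimes\mathrm{Law}(w_{\ne e},M)$. By disintegration, two flexible states that are conditionally independent given $w$ form a flexible pair, in the same sense. Ergodic components of a flexible state are flexible, because invariant events are measurable with respect to $(w_{\ne e},M)$ up to null sets.

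At $\beta=\infty$, local limits are flexible. Indeed, in finite volume the optimum is either the best matching $M^1$ containing $e$ or the best matching $M^0$ avoiding it. Moreover, $w_e$ is independent of $(w_{\ne e},M^0,M^1)$. Both facts pass to a joint subsequential limit. The limiting law is therefore at most $\sum_{i=0}^1\rho\otimes\mathrm{Law}(w_{\ne e},M^i)$.

\subsection{Flux and augmenting paths}

The \emph{flux} $J(M)$ of a state is the spatial average of $M(b)-b$ over black vertices $b$. For any matching, put
\[
D_R(M)=R^{-d}\max_Q\Big|\sum_{b\in Q}(M(b)-b)\Big|,
\]
where $Q$ runs over rectangular boxes in $B_{6R}$, and $b$ over covered black vertices. We call $M$ \emph{flat} if $D_R(M)\to0$. By the ergodic theorem, a state with zero flux is almost surely flat.

For a stationary pair, $s(b)=M'(M(b))$ is a covariant bijection of the black vertices. By mass transport, moving the origin to $s(0)$ preserves the law. So Birkhoff's theorem applies along the components of $K$, with the same limit in both directions. In particular, the velocity $V(b)=\lim_{n\to\pm\infty}(s^n(b)-b)/n$ exists.

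For a set $U$ of vertices, let $M^U$ consist of the edges of $M'$ inside $U$ and the edges of $M$ inside $U^c$. Define $M'^U$ symmetrically.

\begin{lem}\label{lem:flux}
The following hold almost surely for a stationary pair.
\begin{itemize}
\item[(a)] The spatial average of $V$ is $J(M)-J(M')$. If $V\not\equiv0$, there are infinitely many infinite paths.
\item[(b)] If $J(M)+J(M')=0$, then $N$ and $N'$ are flat.
\item[(c)] Fix finitely many infinite paths. Then $D_R(M^U)-D_R(M)\to0$, uniformly over sets $U$ consisting of finite components and of one subpath, finite or infinite, of each fixed path.
\end{itemize}
\end{lem}

\begin{proof}
Put $a(b)=M'(b)-M(b)=M(s^{-1}b)-M(b)$ and $a_m=m^{-1}\sum_{j<m}a\circ s^j$. Then $a_m\to-V$, which gives the first assertion of (a). A path with nonzero velocity has $O(R)$ vertices in $B_R$, whereas a nonempty stationary set has positive density. This gives the second assertion.

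The velocities of $(N,N')$ are $\pm V$, with independent fair signs on different paths. Each path with $V\ne0$ has density zero. So the average of these velocities over $B_R$ tends to zero in $L^2$. By (a), $J(N)=J(N')$. As $J(N)+J(N')=J(M)+J(M')$, we get (b).

For (c), the sum defining $D_R$ changes by $\sum_{b\in U\cap Q}a(b)+O(1)$. The black vertices of $U\cap Q$ form an $s$-invariant set up to $O(R^{d-1})$ points. Hence we may replace $a$ by $a_m$, with error $O(mR^{d-1})$. The resulting sum has norm at most $\sum_{b\in B_{6R}}|a_m(b)|\1_{\{V(b)=0\}}+O(R)$. Apply the ergodic theorem, and then let $m\to\infty$.
\end{proof}

The next lemma is deterministic. It plays the role of the patching theorem of \cite{CSW}, and its linear bound is essential for us. An \emph{augmenting path} is an alternating path joining two uncovered vertices. Switching along it covers both of them.

\begin{lem}\label{lem:repair}
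There are $A,\eps_0>0$, depending only on $d$, with the following property. Let $H$ be a finite set that meets each line parallel to the first axis in a possibly empty interval. Let $R\ge R_0(H,k)$. Suppose that a matching $M$ of $\Z^d\setminus H$ leaves exactly $k$ black and $k$ white vertices uncovered, all in $B_{2R}$, and that $D_R(M)\le\eps_0$. Then $M$ can be made a perfect matching of $\Z^d\setminus H$ by switching successively along $k$ augmenting paths, each with at most $AR$ edges.
\end{lem}

\begin{proof}
A switch changes $D_R$ by $O(R^{1-d})$. So it suffices to find one such path when $D_R(M)\le2\eps_0$. Let $a$ be a large integer, and put $A=2a$ and $n=aR$. Suppose that there is no such path. In this proof, $c$ and $C$ depend only on $d$.

Let $S_0$ be the set of uncovered black vertices, and let $S_{i+1}=S_0\cup M(\partial S_i)$ for $i<n$. Here $\partial S$ is the set of neighbors of $S$ in $\Z^d\setminus H$. By assumption, all vertices of $\partial S_i$ are covered, so $|S_{i+1}|\ge|\partial S_i|+1$.

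The graph $\Z^d\setminus H$ has a perfect matching along lines, so $|\partial S_i|\ge|S_i|$. Also, if a finite black set $S$ has neighbor set $S'$ in $\Z^d$, then exactly $2d(|S'|-|S|)$ edges leave $S\cup S'$. By the isoperimetric inequality,
\[
|S_{i+1}|\ge|S_i|+\max\big(1,\ c|S_i|^{1-1/d}-|H|\big).
\]
Thus $S_R\subseteq B_{4R}$ has at least $cR^d$ vertices.

For black $b\notin H$, let $h(b)$ be the least $i$ with $b\in S_i$, or $n$ if there is none. Put $h(u)=h(M(u))$ at covered white vertices, $h=n$ at uncovered white vertices, and $h=0$ on $H$. For an edge $e=bu$ with $b$ black, put $\nabla h(e)=h(u)-h(b)$. Then $\nabla h\le1$ on edges not touching $H$, and $\nabla h=0$ on $M$.

We have $h\le R$ on $S_R$. The same exploration, started from the uncovered white vertices, gives $cR^d$ vertices of $B_{4R}$ at which $h\ge n-R$. By the $\ell^1$ Poincar\'e inequality,
\begin{equation}\label{eq:low}
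\sum_{e\in E(B_{4R})}|\nabla h(e)|\ge c(a-2)R^d .
\end{equation}

Let $\chi:\R^d\to[0,1]$ be smooth with support in $(-6,6)^d$. Let $\chi_e$ be its value at $R^{-1}$ times the midpoint of $e$. From $|x|=2x_+-x$, for large $R$,
\[
\sum_e\chi_e|\nabla h(e)|\le CR^d+\sum_e\chi_e\nabla h(e)(2dM_e-1).
\]
At a covered vertex $x$, Taylor's formula gives
\[
\sum_{e\ni x}\chi_e(2dM_e-1)=\frac dR\,\nabla\chi(x/R)\cdot(M(x)-x)+O(R^{-2}).
\]
Sum by parts, and combine each black vertex with its partner. The errors, including those from $H$ and the uncovered vertices, are $o(R^d)$. Hence
\begin{equation}\label{eq:cacc}
\sum_e\chi_e|\nabla h(e)|\le CR^d+\frac{2d}R\Big|\sum_bh(b)\nabla\chi(b/R)\cdot(M(b)-b)\Big| .
\end{equation}

First take $\chi=1$ on $[-5,5]^d$. Since $h\le aR$, we get $\sum_{e\in E(B_{5R})}|\nabla h(e)|\le CaR^d$. Next take $\chi=1$ on $[-4,4]^d$, with support in $[-9/2,9/2]^d$. The function $h\,\nabla\chi(\cdot/R)$ is then bounded by $CaR$ and has total variation at most $CaR^d$. Replace it by its averages over cubes of side $\lfloor R/a\rfloor$. By the Poincar\'e inequality, the last sum in \eqref{eq:cacc} changes by at most $CR^{d+1}$. After this replacement, it is at most $Ca^{d+1}\eps_0R^{d+1}$ in absolute value.

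With $\eps_0=a^{-d-1}$, the right side of \eqref{eq:cacc} is at most $CR^d$. This contradicts \eqref{eq:low} for large $a$.
\end{proof}

\subsection{Infinite paths of disagreement}

Let $(g_e)$ be a bounded covariant function of $\omega$. The \emph{drift} of a ray $x_0,x_1,\dots$ is
\[
\lim_{n\to\infty}\frac1n\sum_{j<n}\pm g_{x_jx_{j+1}},
\]
where the sign is $+$ when $x_j$ is black. It depends only on the end defined by the ray. By Birkhoff's theorem, almost surely
\begin{equation}\label{eq:opp}
\text{the two ends of every infinite path have opposite drifts.}
\end{equation}

\begin{prop}\label{prop:pos}
Let $\beta<\infty$, and let $(M,M')$ be an equilibrium pair with $J(M)+J(M')=0$. Almost surely, if $K$ has at least three infinite paths, then all their ends have drift zero.
\end{prop}

\begin{proof}
We use a finite set $H$ and a set $P$ of $2k$ \emph{ports}, with $k$ ports of each color. For $d=2$, take $k=3$, $P=\{0\}\times\{1,\dots,6\}$ and $H=\{1\}\times\{1,\dots,6\}$. For $d\ge3$, work in the first three coordinates, written as strings, and take $k=2$,
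\[
P=\{000,010,011,001\},\qquad H=\big(\{1\}\times\{0,1,2\}^2\big)\cup\{200,210,211\}.
\]
In both cases $H$ has a perfect matching. In the second case, one is given by
\[
\{200,100\},\ \{210,211\},\ \{110,120\},\ \{101,102\},\ \{111,121\},\ \{112,122\}.
\]

Choose any $k$ infinite paths of $(N,N')$. Delete one edge from each, and orient the two resulting rays away from that edge. This gives matchings $(\widehat N,\widehat N')$, which are flat by Lemma~\ref{lem:flux}(b),(c). The first misses $k$ white vertices, and the second misses $k$ black vertices.

Delete from $\widehat N$ all edges touching $H$ or a white port. In the complement of $H$ and the white ports, equally many black and white vertices are now uncovered. Lemma~\ref{lem:repair} gives a perfect matching $N_1$ of this complement that differs from $\widehat N$ on finitely many edges. Obtain $N_2$ from $\widehat N'$ in the same way, using the black ports.

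In $(N_1,N_2)$, each port has one outgoing edge and no incoming edge. Every other vertex outside $H$ has one of each. Hence the ports are the starting points of $2k$ disjoint infinite rays. Any completion of $N_1+N_2$ to a double matching, by edges inside $H\cup P$, is a modification of $K$.

Suppose that $d=2$. Double a perfect matching of $H$, and join the ports in three adjacent pairs. Call a dual edge open if it crosses no infinite path. The faces between $P$ and $H$ lie in a single open cluster. This cluster runs along one side of each of three disjoint bi-infinite paths, so it has at least three ends. However, by the Burton--Keane argument \cite{BK}, the clusters of a stationary percolation on $\Z^2$ almost surely have at most two ends; see also \cite{BLPS}. By Lemma~\ref{lem:gibbs}(b), $K$ almost surely has at most two infinite paths.

Suppose that $d\ge3$. All three pairings of the ports can be realized. Two of them use opposite sides of the square $P$, together with a doubled matching of $H$. The third uses the following two paths, which cover $H$:
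\[
000,100,200,210,211,111,011\qquad\text{and}\qquad010,110,120,121,122,112,102,101,001 .
\]
By Lemma~\ref{lem:gibbs}(b), all three modifications satisfy \eqref{eq:opp}. So any two of the four rays from the ports have opposite drifts. Hence all four drifts vanish.

Only finitely many components are affected in passing from $(\widehat N,\widehat N')$ to $(N_1,N_2)$; include the rays of both pairs among them. Their ends, and the orientations of these ends, are the same before and after. Add the absolute drifts of the outgoing ends, and subtract those of the incoming ends. By \eqref{eq:opp}, bi-infinite paths contribute zero. The total is therefore zero for $(N_1,N_2)$. For $(\widehat N,\widehat N')$, it is the sum of the absolute drifts of the four ends of the chosen paths. These paths were arbitrary, so the proof is complete.
\end{proof}

\begin{prop}\label{prop:zero}
Let $\beta=\infty$, and let $(M,M')$ be an equilibrium pair of flexible states over $w$, with $J(M)+J(M')=0$. Then $K$ almost surely has at most one infinite path.
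\end{prop}

\begin{proof}
We define a directed graph. Every edge $e$ may be crossed from black to white, with gain $w_e$. If $K_e\ge1$, it may also be crossed from white to black, with gain $-w_e$. A simple directed cycle either has length two or gives a modification of $K$. So every closed walk has nonpositive gain, by Lemma~\ref{lem:gibbs}(b).

This graph is strongly connected. Indeed, let $e=bu$, with $b$ black and $K_e=0$. Remove the edges of the flat matching $N$ at $b$ and $u$, and apply Lemma~\ref{lem:repair} with $H=\{b,u\}$. The augmenting path gives a directed walk $u,N(u),\dots,N(b),b$.

Suppose that there are two infinite paths with positive probability. Call $\{x,y\}$ a \emph{link} if $x$ and $y$ lie on different infinite paths, and are joined in both directions by walks of at most $r$ edges, all with $|w_e|\le r$. Fix $r$ so that links exist with positive probability.

A \emph{necklace} consists of subpaths from $x_i$ to $y_i$, $i\in\Z/k\Z$, of $k$ distinct infinite paths, where $2\le k\le2d$ and each $\{y_i,x_{i+1}\}$ is a link. Its gain is the total gain of these subpaths. A necklace can be completed to a closed walk in either direction. So its gain is at most $2dr^2$ in absolute value.

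For black $b$, consider the necklaces that pass from $b$ to $M(b)$ and whose points $x_i,y_i$ are all at graph distance more than $m$ from $b$. Let $X_m(b)$ be the supremum of their gains, with $\sup\emptyset=-\infty$. This decreases in $m$ to a limit $X(b)$. For $m\ge2$ we have $X_{m+2}(b)\le X_m(s^{\pm1}b)$. Hence $X\circ s=X$.

\smallskip
\noindent\textbf{Claim.} $\prob(X(0)>-\infty)>0$.
\smallskip

Suppose not. Call $b$ \emph{$m$-blocked} if $X_m(b)=-\infty$. Since gains are bounded, every black vertex is $m$-blocked for all large $m$. By Poincar\'e recurrence, an infinite path containing one $m$-blocked vertex contains infinitely many in its forward direction.

Call a link \emph{good} if the following holds at each of its two points: within $\ell$ forward steps along the path, there is an $m$-blocked vertex at distance more than $m+r$ from that point. For suitable fixed $m$ and $\ell$, good links exist with positive probability. On this event, the ergodic theorem gives $\kappa>0$ such that, for large $R$, the box $B_R$ contains $\kappa R^d$ good links at mutual distances more than $2(\ell+m)$.

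Regard these links as the edges of a multigraph whose vertices are the infinite paths meeting $B_R$. It has no loops and at most $CR^{d-1}$ vertices. So it has a subgraph of minimum degree at least $c\kappa R$. If there were no cycle of length between $2$ and $2d$, this subgraph would have at least $(c\kappa R-1)^d$ vertices. This is impossible for large $R$.

Such a cycle gives a necklace. After reversing it if necessary, we may assume that its first subpath runs forward. This subpath joins two different good links, so it has more than $\ell$ steps. It therefore passes through an $m$-blocked vertex at distance more than $m$ from all the points $x_i,y_i$. This contradiction proves the claim.

\smallskip
Choose $e\ni0$ such that $\mathcal E=\{e\in M,\ X(0)>-\infty\}$ has positive probability, and let $\mathcal H=\sigma(w_{\ne e},M,M')$. For $m>r+1$, the family of necklaces defining $X_m(0)$ does not depend on $w_e$. When $e\in M$, each of these necklaces crosses $e$ exactly once, with gain $w_e$. So $\mathcal E\in\mathcal H$, and $X(0)-w_e$ is $\mathcal H$-measurable on $\mathcal E$.

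On the other hand, let $Y=X(0)$ when this is finite, and $Y=0$ otherwise. Then $Y$ is bounded and invariant under moving the origin to $s(0)$. Approximate $Y$ in $L^1$ by a bounded local function of $(w,M,M')$. The Birkhoff average of this function along $s$ approximates $Y$ at least as well. On $\mathcal E$, the orbit of $0$ is infinite, so this average does not depend on $w_e$. Hence $X(0)$ is also $\mathcal H$-measurable on $\mathcal E$, up to null sets. The same is then true of $w_e$, which contradicts flexibility.
\end{proof}

\begin{cor}\label{cor:flat}
Every equilibrium state, assumed flexible if $\beta=\infty$, is almost surely flat.
\end{cor}

\begin{proof}
Otherwise some ergodic component $M$ over $w$ is a state of the same kind with deterministic flux $J\ne0$. Its image $M'$ under $x\mapsto-x$ has flux $-J$. Couple the two independently given $w$. By Lemma~\ref{lem:flux}(a), there are infinitely many infinite paths, and some have nonzero velocity. For $\beta=\infty$, this contradicts Proposition~\ref{prop:zero}. For $\beta<\infty$, it contradicts Proposition~\ref{prop:pos}, with $g_{bu}$ a coordinate of $u-b$.
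\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

Let $\omega=(w,\mu)$ be the local limit along the given sequence, and sample $M$ from $\mu$. Given $w$, and independently of $(\mu,M)$, sample $M'$ from the state used to define $\pi$. Then $(M,M')$ is an equilibrium pair over $\omega$, and $\E[M'\mid\omega]=\pi$. Both matchings are flat, by Corollary~\ref{cor:flat}. Let $\cA$ be the event that $K$ has at most two infinite paths.

\medskip
\noindent\emph{Step 1: the complement of $\cA$.} We show that
\begin{equation}\label{eq:g}
g_e:=\E\big[\1_{\cA^c}(M_e-M'_e)\mid\omega\big]=0 .
\end{equation}
If $\beta=\infty$, then $\prob(\cA)=1$ by Proposition~\ref{prop:zero}. If $\beta<\infty$, put $a(b)=g_{bM(b)}-g_{bM'(b)}$, and let $\bar a$ be its Birkhoff average along $s$. Then
\[
\sum_{e\ni0}\E g_e^2=\E[\1_{\cA^c}\,a(0)]=\E[\1_{\cA^c}\,\bar a(0)].
\]
If $0$ lies on an infinite path, $\bar a(0)$ is twice the drift of its forward end. This vanishes on $\cA^c$, by Proposition~\ref{prop:pos}. If $0$ lies on a finite component, reversing that component changes the sign of $\bar a(0)$, and preserves the law by Lemma~\ref{lem:gibbs}(a). This proves \eqref{eq:g}. Consequently, the matching $M^*$ that equals $M'$ on $\cA$ and $M$ on $\cA^c$ satisfies $\E[M^*\mid\omega]=\pi$.

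\medskip
\noindent\emph{Step 2: exchanging the matchings in a box.} On $\cA$, let $U\supseteq B_R$ consist of the finite components meeting $B_R$, and the part of each infinite path between its first and last visits to $B_R$. At most four edges of $K$ leave $U$. Each of $M^U$ and $M'^U$ has at most four uncovered vertices. They lie in $B_{R+1}$, and their colors are balanced because $U$ is finite.

By Lemmas~\ref{lem:flux}(c) and \ref{lem:repair}, almost surely on $\cA$ and for all large $R$, each of these matchings can be made perfect by at most two augmenting paths of length at most $AR$. Choose the paths by a fixed rule, and call the result $(\widetilde M,\widetilde M')$. In $E(B_R)$, the matching $\widetilde M$ agrees with $M'$ except on at most $CR$ edges. Moreover, $\widetilde M+\widetilde M'$ differs from $K$ only inside a connected set of at most $CR$ edges containing the origin.

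Let $W_n$ be the maximum of $\sum|w_e|$ over connected sets of at most $n$ edges containing the origin. We use the following theorem of Cox, Gandolfi, Griffin and Kesten \cite{CGGK}. For i.i.d.\ nonnegative site weights with a finite moment of order greater than $d$, the largest weight of a connected set of $n$ sites containing the origin is almost surely at most $Cn$ for large $n$. Apply this to the site weights $\sum_{i=1}^d|w_{\{x,x+\mathbf e_i\}}|^{2/d}$. With probability tending to one, we also have $|w_e|\le n^{d/2}$ throughout $B_n$. Hence
\[
W_n\le Cn\,(n^{d/2})^{1-2/d}=Cn^{d/2}
\]
with probability tending to one.

Let $\cG$ be the event that $\cA$ holds, the repair is possible, all changes take place in $E(B_{R'})$, and
\[
|w\cdot(\widetilde M+\widetilde M'-K)|\le CR^{d/2}.
\]
If $R'=R'(R)>R$ is large enough, then $\prob(\cA\setminus\cG)\to0$ as $R\to\infty$. Off $\cG$, we set $(\widetilde M,\widetilde M')=(M,M')$.

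For fixed $\omega$, the map $(M,M')\mapsto(\widetilde M,\widetilde M')$ is at most $e^{CR}$-to-one. To invert it on $\cG$, list the augmenting paths and the edges of $K$ leaving $U$. There are at most $e^{CR}$ such lists. The list determines $(M^U,M'^U)$ and $K$, hence $U$, and hence $(M,M')$.

\medskip
\noindent\emph{Step 3: comparison of free energies.} Let $F^M$ be the free energy in $B_{R'}$ with the boundary condition given by $M$. Condition on $\omega$ and on both matchings outside $E(B_{R'})$. Write $\E'$ and $\Ent'$ for the conditional mean and entropy, and restrict inner products to $E(B_{R'})$. Let $v\in[-1,1]^{E(B_R)}$. By the Gibbs variational principle, Step~2 and Lemma~\ref{lem:gibbs}(a),
\begin{align*}
F^M(w+v)+F^{M'}(w)&\ge\E'\big[(w+v)\cdot\widetilde M+w\cdot\widetilde M'\big]+\beta^{-1}\Ent'(\widetilde M,\widetilde M')\\
&\ge v\cdot\E'\widetilde M+\E'[w\cdot K]+\beta^{-1}\Ent'(M,M')-CR^{d/2}\\
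&=v\cdot\E'\widetilde M+F^M(w)+F^{M'}(w)-CR^{d/2}.
\end{align*}
Here we used $R\le R^{d/2}$. Now average given $\omega$, and compare $\widetilde M$ with $M^*$. We obtain
\[
\Psi(v):=\int\big(F^M(w+v)-F^M(w)\big)\,\mu(dM)\ge v\cdot\pi-\prob(\cA\setminus\cG\mid\omega)\,\|v\|_1-CR^{d/2}.
\]
Take $C_1=C+1$. With probability tending to one as $R\to\infty$,
\begin{equation}\label{eq:open}
\Psi(v)>v\cdot\pi-\eta\|v\|_1-C_1R^{d/2}\qquad\text{for all }v\in[-1,1]^{E(B_R)}.
\end{equation}

For fixed $R$, this is an open condition on $(w,\mu,\pi)$. The triple $(w,\mu_L,\pi(w))$, viewed from $z$, converges in law to $(w,\mu,\pi(w))$. Indeed, the law of $w$ is fixed, and each $\pi_e$ can be approximated in probability by continuous functions. By the portmanteau theorem, \eqref{eq:open} also holds for $\mu_L$ viewed from $z$, with probability tending to one in the iterated limit.

Finally, suppose that $z+B_{R'}\subseteq\Lambda_L$. If $\beta<\infty$, Jensen's inequality gives
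\[
F_L(w+v)-F_L(w)=\beta^{-1}\log\int e^{\beta(F^M(w+v)-F^M(w))}\mu_L(dM)\ge\Psi(v).
\]
If $\beta=\infty$, the same lower bound follows by reoptimizing inside $z+B_{R'}$. This proves \eqref{eq:sub}. \qed

\subsection{Proofs of Theorem~\ref{thm:decay} and Corollary~\ref{cor:diff}}

The preceding proof used only that the state defining $\pi$ is an equilibrium state over $w$, flexible if $\beta=\infty$. So the convergence in Theorem~\ref{thm:decay} holds with $\pi=\E[M\mid w]$ for every such state $M$. Since $P_{1/2}$ is injective on $L^2$, all these states give the same $\pi$. Automorphisms of $\Z^d$ preserve this class of states, so $\pi$ is covariant under all of them. This completes the proof of Theorem~\ref{thm:decay}.

By Lemma~\ref{lem:var}, $\beta f(\beta)=\max(\beta\mathfrak e+\mathfrak h)$, where the maximum is over the compact set of laws of states over $w$. The weight per site $\mathfrak e$ is continuous on this set, and the entropy per site $\mathfrak h$ is upper semicontinuous. Hence $\beta f(\beta)$ is convex, and each of its one-sided derivatives is the value of $\mathfrak e$ at some equilibrium state. Every equilibrium state has $\mathfrak e=d\,\E[w_e\pi_e]$. So this convex function is differentiable, and therefore continuously differentiable. \qed

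\section{Proof of the central limit theorem}\label{sec:clt}

The smoothing in Lemma~\ref{lem:weak} is harmless here, because Hoeffding components of high order contribute little to the variance of $F_L$.

For a function $\varphi$ of the weights with $|\varphi|\le1$, put
\[
I_e\varphi=\int\rho(ds')\int_{s'}^{w_e}\varphi\big|_{w_e=s}\,ds .
\]
By \eqref{eq:ass}, this is unaffected by changing $\varphi$ on a null set. It has mean zero in $w_e$, and is bounded by the square integrable function $\int|w_e-s'|\,\rho(ds')$. By \eqref{eq:ass} and dominated convergence,
\begin{equation}\label{eq:cont}
\|I_e\varphi\|_2\to0\quad\text{as }\E|\varphi|\to0,\qquad\text{uniformly over }e\text{ and }|\varphi|\le1.
\end{equation}

Since $p^L_e=\partial_{w_e}F_L$, we have
\[
I_ep^L_e=F_L-\E[F_L\mid w_{\ne e}]=\sum_{A\ni e}(F_L)_A .
\]
Define the covariant, centered, square integrable variables
\[
h_e=\sum_{A\ni e}|A|^{-1}(I_e\pi_e)_A .
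\]
Then
\[
F_L-\E F_L-\sum_{e\in E_L}h_e=\sum_{A\ne\emptyset}|A|^{-1}\sum_{e\in A\cap E_L}(I_eq_e)_A .
\]
The operator $I_e$ commutes with conditioning on $(S,w_{S^c},w_e)$. By orthogonality and the Cauchy--Schwarz inequality, for every $k\ge1$,
\begin{align*}
\Big\|F_L-\E F_L-\sum_{e\in E_L}h_e\Big\|_2^2&\le\sum_{e\in E_L}\sum_{A\ni e}|A|^{-1}\|(I_eq_e)_A\|_2^2\\
&\le\sum_{e\in E_L}\Big(2^k\|I_e\bar q_e\|_2^2+k^{-1}\|I_eq_e\|_2^2\Big).
\end{align*}
By Lemma~\ref{lem:weak} and \eqref{eq:cont}, the right side is at most $o(L^d)+CL^d/k$. Letting $k\to\infty$, we obtain
\begin{equation}\label{eq:approx}
\Big\|F_L-\E F_L-\sum_{e\in E_L}h_e\Big\|_2=o(L^{d/2}).
\end{equation}

Let $h^r_e$ be the part of $h_e$ coming from sets $A$ that lie within distance $r$ of $e$. The same Cauchy--Schwarz bound gives
\[
\Big\|\sum_{e\in E_L}(h_e-h^r_e)\Big\|_2\le\eps_rL^{d/2},\qquad\text{where }\eps_r\to0\text{ as }r\to\infty .
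\]
The field $(h^r_e)$ is stationary, centered, square integrable and finitely dependent. By the classical central limit theorem for such fields, the variance of $L^{-d/2}\sum_{e\in E_L}h^r_e$ tends to some $\sigma_r^2<\infty$, and this sum converges in law to $N(0,\sigma_r^2)$. By \eqref{eq:approx}, its $L^2$ distance from $L^{-d/2}(F_L-\E F_L)$ is at most $\eps_r+o(1)$. Hence $\sigma_r$ converges to some $\sigma<\infty$, and both limits in Theorem~\ref{thm:clt} hold. The next lemma shows that $\sigma>0$. \qed

\begin{lem}
We have $\Var(F_L)\ge cL^d$.
\end{lem}

\begin{proof}
The functions $m_e(s)=\E[p^L_e\mid w_e=s]$ are nondecreasing, take values in $[0,1]$, and satisfy $\sum_{e\in E_L}\E\, m_e(w_e)=L^d/2$. Choose $s_0$ with $\rho((s_0,\infty))=1/(4d)$. Since $|E_L|\le dL^d$, we have $\sum_em_e(s)\ge L^d/4$ for $s\ge s_0$.

The function $\kappa(s)=\Cov(w_e,\1_{\{w_e>s\}})$ is nonnegative, and is positive in the interior of the support of $\rho$. Therefore
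\[
\Cov\Big(F_L,\sum_{e\in E_L}w_e\Big)=\int\kappa(s)\sum_{e\in E_L}m_e(s)\,ds\ge cL^d .
\]
The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Open questions}\label{sec:open}

\begin{itemize}
\item Does Theorem~\ref{thm:decay} hold with $\theta=0$? At zero temperature, Proposition~\ref{prop:zero} shows that two conditionally independent limiting ground states differ along at most one infinite path. It remains to exclude this last path.

\item What is the rate of convergence in Theorem~\ref{thm:clt}? Our use of ergodic theory gives none.

\item Can the density assumption in \eqref{eq:ass} be removed? The proof of Lemma~\ref{lem:weak} moves each weight by a small amount, which is not possible for discrete weights.

\item Does the theorem hold on nonbipartite lattices, such as the triangular lattice? Both Lemma~\ref{lem:repair} and the reconnection of infinite paths use bipartiteness.
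\end{itemize}

\end{document}
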